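\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Cond}[Thm]{Condition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem*{Not*}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\begin{document}

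\title{Whitehead groups and the $K$-theory of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $K$-theoretic Farrell--Jones conjecture, with
coefficients, for every amenable group. In particular the Whitehead
groups of a torsion-free amenable group vanish, over $\Z$ and over
every field, and amenable groups satisfy the strong Bass conjecture
over every integral domain.
\end{abstract}

\maketitle

\section{Introduction} \label{Sintro}

Let $\Gamma$ be a group and let $k$ be either a field or $\Z$. We
write $\Wh^k(\Gamma)$ for $K_1(k\Gamma)$ modulo the classes of the
units $a\gamma$, where $a\in k^\times$ and $\gamma\in\Gamma$, so that
$\Wh^{\Z}(\Gamma)$ is the ordinary Whitehead group. Farrell and
Linnell \cite[Theorem 1.1]{FL} proved that $\Wh^k(\Gamma)$ is a
torsion group when $\Gamma$ is torsion-free elementary amenable and
$k$ is a field of prime characteristic. They expected the same in
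characteristic zero. We shall prove

\begin{Thm} \label{Twh}
Let $\Gamma$ be a torsion-free amenable group and let $k$ be a field
or $\Z$. Then $\Wh^k(\Gamma)=0$, $\tilde K_0(k\Gamma)=0$, and
$K_i(k\Gamma)=0$ for all $i<0$.
\end{Thm}

For elementary amenable groups with torsion, again in prime
characteristic, they showed that $K_0(k\Gamma)\otimes\mathbb Q$ is
induced from finite subgroups \cite[Theorem 1.2]{FL}. This has the
following integral form, in which the colimit is taken over the finite
subgroups of $\Gamma$ and the inclusions and conjugations between
them.

\begin{Thm} \label{TK0}
Let $\Gamma$ be an amenable group and let $k$ be any field. Then
induction gives an isomorphism $\colim_G K_0(kG)\to K_0(k\Gamma)$, and
$K_i(k\Gamma)=0$ for all $i<0$.
\end{Thm}

Both theorems will be deduced from a case of the conjecture of Farrell
and Jones \cite{FJ}, which we recall in the form given to it by
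Bartels and Reich \cite{BR}. Here $E_{\mathrm{vc}}\Gamma$ is the
classifying space for the family of virtually cyclic subgroups.

\begin{Conj}[The $K$-theoretic Farrell--Jones conjecture] \label{CFJ}
For every additive category $\cA$ with an action of $\Gamma$ and every
$n\in\Z$, the assembly map
$H_n^\Gamma(E_{\mathrm{vc}}\Gamma;\mathbf K_{\cA})\to
K_n(\cA\rtimes\Gamma)$ is bijective.
\end{Conj}

See \cite{Lueck} for a survey. The earlier results closest to ours
establish Conjecture \ref{CFJ}
\begin{enumerate}
\item for virtually poly-$\Z$ groups \cite{BFL}, and more generally
for virtually solvable groups \cite{Wegner15};
\item for elementary amenable groups of finite Hirsch length (a
theorem of Wu, see \cite[\S7]{GP});
\item for elementary amenable groups and coefficient rings of
characteristic $N>0$, after $N$ has been inverted
\cite[Theorem 0.3]{BLRapp}.
\end{enumerate}
The amenable case is recorded as open in \cite[\S7]{GP}. Our main
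result is

\begin{Thm} \label{Tmain}
Conjecture \ref{CFJ} is true for every amenable group. More generally,
it is true for every group which satisfies Condition \ref{Cxi}.
\end{Thm}

\begin{Cond} \label{Cxi}
For every finite $S\subseteq\Gamma$ and every $\delta>0$ there are a
finite set $B\subseteq\Gamma$ and a map $\xi$ from $\Gamma$ to the
unit ball of a real Hilbert space such that
\[
\|\xi(g)-\xi(g')\|\le\delta\ \text{ if } g'\in SgS,\qquad
\|\xi(g)-\xi(g')\|\ge1\ \text{ if } g'\notin BgB.
\]
\end{Cond}

We do not know how to dispense with this condition, so we make no
claim about Conjecture \ref{CFJ} for arbitrary groups. Nor do we treat
$L$-theory.

As in \cite[\S5]{FL}, Theorem \ref{TK0} has consequences for
idempotents and for the Hattori--Stallings rank $r_P$ of a projective
module $P$.

\begin{Thm} \label{TBass}
Let $\Gamma$ be an amenable group and let $k$ be an integral domain.
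\begin{enumerate}[\normalfont(i)]
\item The strong Bass conjecture holds: if $P$ is a finitely generated
projective $k\Gamma$-module and the order of $g\in\Gamma$ is infinite
or not invertible in $k$, then $r_P(g)=0$.
\item If $k$ has characteristic $p>0$ and all finite subgroups of
$\Gamma$ are $p$-groups, then $0$ and $1$ are the only idempotents of
$k\Gamma$.
\end{enumerate}
\end{Thm}

The interest here lies in prime characteristic. Over $\mathbb C$ and
$\Z$, part (i) is due to Berrick, Chatterji and Mislin \cite{BCM}, and
the recent preprint \cite{OAIBass} proves it for all groups. According
to \cite{OAIdf}, part (ii) is false for general torsion-free groups.

The proof of Theorem \ref{Tmain} combines a transfer with a flow, as
do the proofs for hyperbolic and CAT(0) groups
\cite{BLRhyp,BL,Wegner12,BKW}. Having no useful geodesics, we take the
translation flow on the space of \emph{all} Lipschitz paths in a Rips
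complex. The transfer then exists for every group (Section
\ref{Stransfer}), but the flow space is infinite dimensional, and the
usual construction of long thin covers does not apply. In its place we
show that the flow lines can be cut, at times of arbitrarily small
density, so that what is left uncut follows cosets of abelian
subgroups (Sections \ref{Sflows} and \ref{Spaths}). Section
\ref{Scontrol} converts this into a vanishing statement.

Sparse cuts of this kind are the markers of topological dynamics. They
need not exist in infinite dimensions \cite{Shi}. We obtain them
because the number of paths grows at a fixed exponential rate, whereas
$\delta$ in Condition \ref{Cxi} is at our disposal. The idea that
entropy at a fine scale limits dimension at a coarse scale comes from
Lindenstrauss and Weiss \cite{LW}, and an exponential count of paths
is also played against dimension, by a different method, in
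\cite{OAIBass}. Band-limited functions were used in this area by
Gutman and Tsukamoto \cite{GT}. The iterated decomposition of Section
\ref{Scontrol} is in the spirit of \cite{GWY,RTY}.

\section{Preliminary results} \label{Sprelim}

\begin{Not*}
All $K$-theory is nonconnective. For dg categories we use its
invariance under quasi-equivalence, its compatibility with filtered
colimits, and the localization sequence of a Verdier quotient
\cite{BGT}. We let $\cV$ denote the family of virtually abelian
subgroups of $\Gamma$; a \emph{$\cV$-set} is a $\Gamma$-set with
stabilizers in $\cV$. For $H\le\Gamma$, the category $\cA\rtimes H$
has the same objects as $\cA$, and a morphism $P\to Q$ is a finite sum
of components $a_g\in\cA(gP,Q)$ with $g\in H$. Finally
$\N=\{1,2,\dots\}$.
\end{Not*}

\begin{Lem} \label{Lamen}
Amenable groups satisfy Condition \ref{Cxi}.
\end{Lem}
\begin{proof}
Choose a nonempty finite set $F$ with $|sF\triangle F|\le\delta^2|F|/2$
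for $s\in S\cup S^{-1}$. Let $\nu_g$ be the distribution of
$x^{-1}gx'$, where $x,x'$ are independent and uniform in $F$, and put
$\xi(g)=\sqrt{\nu_g}\in\ell^2(\Gamma)$ and $B=FF^{-1}$. If $g'\in SgS$
then $\|\xi(g)-\xi(g')\|^2\le\|\nu_g-\nu_{g'}\|_1\le\delta^2$. If
$g'\notin BgB$ then the two supports are disjoint.
\end{proof}

The next reduction iterates Karoubi's cone construction.

\begin{Lem} \label{Lreduce}
Suppose that $K_*(\cA\rtimes\Gamma)=0$ for every $\cA$ such that
$K_*(\cA\rtimes H)=0$ for all $H\in\cV$. Then $\Gamma$ satisfies
Conjecture \ref{CFJ}.
\end{Lem}
\begin{proof}
Let $Q(\cA)$ be the cofiber of the assembly map relative to $\cV$.
Every member of $\cV$ satisfies the conjecture \cite{BFL,Wegner15}, so
by the transitivity principle \cite{BFL} it is enough to show that
$Q(\cA)$ is contractible for every $\cA$.

Put $\Lambda=\coprod_{H\in\cV}\Gamma/H$. Consider families
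$(P_j,\lambda_j)$, indexed by subsets of $\N$, with $P_j\in\cA$ and
labels $\lambda_j\in\Lambda\sqcup\{*\}$, only finitely many labels
being $*$. They form an additive $\Gamma$-category $\cA'$, whose
morphisms are the row- and column-finite matrices in which all but
finitely many nonzero entries join equal labels. Embed $\cA$ in $\cA'$
using the label $*$; it is equivalent to the subcategory of finite
families. Let $\mathcal C\subseteq\cA'$ be the subcategory in which
$*$ does not occur and all nonzero entries join equal labels, and let
$\mathcal P$ consist of the finite families in $\mathcal C$. In both
$\cA'$ and $\mathcal C$ the finite families define Karoubi
filtrations, the two quotients are equivalent, and $\mathcal C$ has an
equivariant Eilenberg swindle. All this persists after applying
${}\rtimes H$. Hence there are cofiber sequences
\[
K(\mathcal P\rtimes H)\longrightarrow K(\cA\rtimes H)
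\longrightarrow K(\cA'\rtimes H),
\]
compatible with assembly, in which the first map forgets the labels.
If $H\in\cV$ then $H$ fixes a point of $\Lambda$, so the first map is
split surjective and the second is zero. The assembly map for
$\mathcal P$ is
$H^\Gamma_*(E_{\cV}\Gamma\times\Lambda;\mathbf K_\cA)\to
H^\Gamma_*(\Lambda;\mathbf K_\cA)$, which is bijective, so
$Q(\cA)\simeq Q(\cA')$. Thus the colimit $\cA_\infty$ of
$\cA\to\cA'\to\cA''\to\cdots$ has $K_*(\cA_\infty\rtimes H)=0$ for all
$H\in\cV$, and
$Q(\cA)\simeq Q(\cA_\infty)\simeq K(\cA_\infty\rtimes\Gamma)$.
\end{proof}

\begin{Not} \label{Nflow}
Let $Y$ be a locally compact metric space with a proper cocompact
isometric action of $\Gamma$ and a commuting continuous flow, written
$y\mapsto y^\tau$. Put $W^I=\{y^\tau\mid y\in W,\ \tau\in I\}$.
Subsets of $Y$ and functions on $Y$ are understood to be
$\Gamma$-invariant, unless they belong to a family described as
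equivariant. An \emph{orbit} is an orbit of the flow, and a
\emph{subflow} is a closed union of orbits. For closed $W$ put
\[
\capa W=\sup_m m\bigl(W^{[0,1]}/\Gamma\bigr),
\]
where $m$ runs over the flow-invariant probability measures on
$Y/\Gamma$. For subflows $Y',Y''$, let $\cost(Y',Y'')$ be the infimum
of the numbers $\eps$ with the following property: for every closed
set $E\subseteq Y'\setminus Y''$ there is a closed set $W$ with
$\capa W\le\eps$ which meets the orbit of each point of $E$.

A bounded continuous function $F$ on a subflow has \emph{bandwidth}
$\omega$ if each function $\tau\mapsto F(y^\tau)$ has Fourier
transform supported in $[-\omega,\omega]$. For $\phi\in L^1(\R)$ put
$\phi_L(\tau)=\phi(\tau/L)/L$ and
$(\phi*F)(y)=\int\phi(\tau)F(y^\tau)\,d\tau$. We fix a strictly
positive Schwartz function $\kappa$ of integral $1$ whose Fourier
transform is supported in $[-1,1]$. Thus $\kappa_L*F$ always has
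bandwidth $1/L$.
\end{Not}

\begin{Lem} \label{Lcost}
If $\capa W<\eps$, then $W$ has a closed neighborhood $W'$ with
$\capa W'<\eps$. For any three subflows,
$\cost(Y_1,Y_3)\le\cost(Y_1,Y_2)+\cost(Y_2,Y_3)$.
\end{Lem}
\begin{proof}
Let $W_j$ be the closed $1/j$-neighborhood of $W$. If
$\capa W_j\ge\eps$ for all $j$, a weak limit of nearly optimal
measures gives mass at least $\eps$ to each $W_j^{[0,1]}/\Gamma$, and
so to their intersection $W^{[0,1]}/\Gamma$. This proves the first
statement. For the second, given $E\subseteq Y_1\setminus Y_3$, choose
$W$ for $E\cap Y_2$ and enlarge it to $W'$. The points of $E$ whose
orbits miss the interior of $W'$ form a closed subset of
$Y_1\setminus Y_2$. Choose a second set for these, and note that
$\capa$ is subadditive.
\end{proof}

\begin{Lem} \label{Lmark}
Let $Y'$ be a subflow and let $\alpha$ range over a $\Gamma$-set. Let
$F_\alpha\colon Y'\to[0,M]$ be an equivariant family of functions of
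bandwidth $\omega$, and let $O_\alpha$ be an equivariant family of
flow-invariant relatively open subsets of $Y'$. Suppose that
$\sum_{\{\alpha\mid y\in O_\alpha\}}F_\alpha(y)\le n$ for all $y$. Let
$Y''$ be the set of $y$ such that no $F_\alpha-1$ with $y\in O_\alpha$
takes both signs on the orbit of $y$. Then $Y''$ is a subflow and
$\cost(Y',Y'')\le c_Mn\omega$, where $c_M$ depends only on $M$.
\end{Lem}
\begin{proof}
Each point of $Y'\setminus Y''$ has a compact neighborhood
$V\subseteq O_\alpha$, for some $\alpha$ and $T$, such that
$F_\alpha-1$ takes both signs on $y^{[-T,T]}$ for every $y\in V$.
Hence $Y''$ is closed. Given $E$, cover it by finitely many sets
$\Gamma V$, and let $W$ be the union of the corresponding sets
$\Gamma(V^{[-T,T]}\cap F_\alpha^{-1}(1))$. By the ergodic theorem it
suffices to show, for fixed $y$, that $y^\tau\in W$ for at most
$c_Mn\omega T+O(1)$ values $\tau\in[0,T]$. Each such value is a zero
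of a function $G_\alpha(\tau)=F_\alpha(y^\tau)-1$ with $y\in O_\alpha$
and $G_\alpha\not\equiv0$.

The function $G_\alpha$ is entire with
$|G_\alpha(z)|\le(M+1)e^{\omega|z|}$, and on $\R$ it is
$M\omega$-Lipschitz by Bernstein's inequality. By Jensen's formula it
has at most $e\omega r+\log((M+1)/|G_\alpha(a)|)$ zeros within
distance $r$ of a real point $a$. At most $2n$ of our functions have
$G_\alpha(0)>-1/2$, and each has at most $e\omega T+O(1)$ zeros in
$[0,T]$. For the others, consider a component $J$ of
$\{\tau\in[0,T]\mid G_\alpha(\tau)>-1/2\}$ which contains a zero. At
its left endpoint $G_\alpha=-1/2$. So $|J|\ge1/(2M\omega)$, and $J$
contains at most $e\omega|J|+\log(2M+2)=O_M(\omega|J|)$ zeros. The
total length of all these components is at most $2nT$.
\end{proof}

\begin{Cor} \label{Cfreeze}
Let $F_1,\dots,F_n$ be real functions of bandwidth $\omega$ on a
subflow $Y'$, and let $Y''$ be the union of the orbits on which they
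are all constant. Then $\cost(Y',Y'')\le C_0n\omega$, where $C_0$ is
an absolute constant.
\end{Cor}
\begin{proof}
The second derivative $F_j''$ along the flow is a convolution of $F_j$
with a Schwartz function, so it has bandwidth $\omega$. It takes both
signs on any orbit where the bounded function $F_j$ is not constant.
Apply Lemma \ref{Lmark} with $M=2$ to $1+cF_j''$, for small $c>0$.
\end{proof}

We refer to passing from $Y'$ to $Y''$ as \emph{freezing} the
functions $F_j$.

\section{Periodic approximation of flows} \label{Sflows}

We keep Notation \ref{Nflow}. A continuous map $v$ from $Y$ to a
Hilbert space has \emph{complexity} $(C,\delta,w)$ if, for every
$A\ge1$, we can cover $Y$ by at most $e^{CAw}$ sets so that
$\|v(y_1^\tau)-v(y_2^\tau)\|\le\delta$ whenever $y_1,y_2$ lie in the
same set and $|\tau|\le Aw$.

\begin{Thm} \label{Tperiodic}
Given $C,\eta,\eps>0$, there is $\delta>0$ such that the following
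holds for all large $w$. Let $v$ map $Y$ to the unit ball of $\R^N$,
where $N\le w^3$. Suppose that $v$ has complexity $(C,\delta,w)$ and
is $\delta$-Lipschitz along orbits. Then there are a subflow $Y_1$
with $\cost(Y,Y_1)\le\eps$ and a continuous map $f$ from $Y_1$ to a
Euclidean space such that
\begin{enumerate}[\normalfont(i)]
\item along each orbit, $f$ has a period in $(0,w^5]$;
\item if $f(y_1)=f(y_2)$, then
$\int_0^w\|v(y_1^\tau)-v(y_2^\tau)\|^2\,d\tau\le\eta w$.
\end{enumerate}
\end{Thm}

The main step concerns maps which move much more slowly.

\begin{Lem} \label{Lslow}
Given $C,\eps>0$, there is $\delta>0$ such that the following holds
for all large $w$. Let $X$ have complexity $(C,\delta,w)$ and be
$C/w$-Lipschitz along orbits. Let $Y_X$ be the union of the orbits
whose image under $X$ has diameter at most $1$. Then
$\cost(Y,Y_X)\le\eps$.
\end{Lem}
\begin{proof}
We take $\delta\le10^{-4}$. The constants $C_1,C_2,A,\beta$ below
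depend only on $C$ and $\eps$.

\medskip\noindent
Step 1. \emph{Reduction to $O(w)$ coordinates.}
The image of $X$ has a $\delta$-net $\mathcal N$ with at most $e^{Cw}$
points. Let $G_1,\dots,G_n$ be independent standard Gaussian linear
forms on its span, and put $z_0(x)=(e^{iG_j(x)})_j\in\mathbb C^n$. Use
the norm $|z|=\frac1n\sum|z_j|$. If $\|x-x'\|\ge1/2$, the expectation
of $|z_0(x)-z_0(x')|$ is at least $1-e^{-1/8}>1/9$. Hence, by
Hoeffding's inequality and Gaussian concentration, a given pair
$x,x'\in\mathcal N$ satisfies
\[
|z_0(x)-z_0(x')|\le2\|x-x'\|,\qquad
|z_0(x)-z_0(x')|\ge\tfrac1{10}\ \text{ if }\|x-x'\|\ge\tfrac12,
\]
except with probability exponentially small in $n$. With
$n=\lceil C_1w\rceil$ we can therefore arrange this for all pairs.
Average the vectors $z_0(x)$ by a partition of unity subordinate to
the sets $\{y\mid\|X(y)-x\|<2\delta\}$. This gives a continuous map
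$z\colon Y\to\mathbb C^n$, with coordinates of modulus at most $1$,
such that
\begin{equation} \label{Ez}
\begin{aligned}
|z(y_1)-z(y_2)|&\le2\|X(y_1)-X(y_2)\|+8\delta,\\
|z(y_1)-z(y_2)|&\ge\tfrac1{12}\quad\text{if }\|X(y_1)-X(y_2)\|>1.
\end{aligned}
\end{equation}

\medskip\noindent
Step 2. \emph{Removal of the lowest frequencies.}
Choose $A$ so that $2C_0n/(Aw)\le\eps/2$. Freezing $\kappa_{Aw}*z$
gives a subflow $Y'$ with $\cost(Y,Y')\le\eps/2$. Let $\phi$ and
$\psi$ be smooth compactly supported probability densities, with
$\phi$ supported within $1/(800C)$ of $0$ and
$\|\psi-\kappa_A\|_1\le1/200$. Then $|z-\phi_w*z|\le1/200$. Every
orbit in $Y'\setminus Y_X$ contains a point at which $z$ differs by at
least $1/24$ from the constant $\kappa_{Aw}*z$, and at this point
$|(\phi-\psi)_w*z|\ge1/24-1/100$. List the real and imaginary parts of
the coordinates of $(\phi-\psi)_w*z$, and their negatives, as
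$Q_1,\dots,Q_{4n}$. For a suitable $C_2\ge1$ we have the following.
\begin{enumerate}[(a)]
\item Every orbit in $Y'\setminus Y_X$ contains a point where some
$Q_j$ exceeds $1/50$.
\item Each $Q_j$ is $C_2/w$-Lipschitz along orbits, and its integrals
over orbit segments are bounded, because $\int(\phi-\psi)=0$.
\item By \eqref{Ez} there is a list of at most $e^{C_2w}$ points such
that each $y\in Y$ has a point $y_0$ in the list with
$\sum_j|Q_j(y^\tau)-Q_j(y_0^\tau)|\le80n\delta$ for $0\le\tau\le w$.
\end{enumerate}

\medskip\noindent
Step 3. \emph{The first function to reach its threshold.}
For $\theta_j\in[1/100,1/50]$ put
\[
A_j=\{y\mid Q_j(y)\ge\theta_j,\ Q_i(y)\le\theta_i\text{ for all }i<j\}.
\]
By (a), every orbit in $Y'\setminus Y_X$ meets some $A_j$. Let
$\eps'>0$. We claim that if $\delta$ is small and $w$ is large, the
thresholds can be chosen so that each segment $y^{[0,w]}$ meets at
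most $\eps'w$ of the sets $A_j$.

Divide $[0,w]$ into $q$ equal intervals, with left endpoints
$\tau_1,\dots,\tau_q$, and put $\rho=C_2/q$. Given $y$, define
\[
L_j=\{l\mid Q_i(y^{\tau_l})\le\theta_i+\rho\text{ for all }i<j\},
\qquad m_j(y)=\max_{l\in L_j}Q_j(y^{\tau_l}),
\]
where $\max\emptyset=-\infty$. If the segment meets $A_j$, then
$m_j(y)\ge\theta_j-\rho$ by (b). If $m_j(y)>\theta_j+\rho$, then
$L_{j+1}\ne L_j$, which can happen at most $q$ times. Take $y_0$ from
(c) and define $m_j(y_0)$ using the same sets $L_j$. It differs from
$m_j(y)$ by more than $\rho$ for at most $80nq\delta/\rho$ indices. So
the number of sets $A_j$ which the segment meets is at most
\begin{equation} \label{Ecount}
q+80nq\delta/\rho+\#\{j\mid|m_j(y_0)-\theta_j|\le2\rho\}.
\end{equation}
There are at most $(4n+1)^q$ decreasing sequences $(L_j)$ of subsets
of $\{1,\dots,q\}$. Hence $(m_j(y_0))_j$ belongs to a set of at most
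$e^{C_2w}(4n+1)^q$ sequences which does not depend on the thresholds.
Choose the thresholds independently and uniformly. The probability
that the last term of \eqref{Ecount} exceeds $\eps'w/2$ for one of
these sequences is at most
\[
e^{C_2w}(4n+1)^q\,2^{4n}(400\rho)^{\eps'w/2}.
\]
Fix $q$ so large that this tends to $0$ as $w\to\infty$. Then choose
$\delta$ so that the middle term of \eqref{Ecount} is at most
$\eps'w/4$. The claim follows.

\medskip\noindent
Step 4. \emph{Cutting.}
Put $b=w/(400C_2)$. The closed sets $A_j^{[-b,b]}$ have multiplicity
at most $\eps'w$, and $Q_j>1/200$ on the $j$th. So there are
continuous functions $a_j\colon Y\to[0,1]$ with $\sum a_j\le\eps'w$,
where $a_j=1$ on $A_j^{[-b,b]}$ and $a_j=0$ wherever $Q_j\le1/200$.
Choose $\beta$ so that $\kappa_{\beta w}$ has more than half of its
mass in $[-b,b]$, and put $F_j=2\kappa_{\beta w}*a_j$. Then $F_j>1$ on
$A_j$. If $F_j\ge1$ on a whole orbit, then each point of the orbit is
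within time $b$ of a point where $a_j>0$, so $Q_j\ge1/400$ on the
orbit, contrary to (b). Therefore some $F_j-1$ takes both signs on
each orbit in $Y'\setminus Y_X$. Lemma \ref{Lmark} gives
$\cost(Y',Y_X)\le2c_2\eps'/\beta$, and we take
$\eps'=\beta\eps/(4c_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tperiodic}]
We shall pass to a smaller subflow four times, each time at cost at
most $\eps/4$. We may assume that $N\ge2$. Put $\rho=\sqrt\eta/5$.

For a window $\phi$ let $\|\phi\|_*=2\pi\sup_s\sum_m|\phi(s+2\pi m)|$.
By periodization and Parseval's formula, if $h$ is a bounded vector
valued function, then the sequence
$\bigl(\int\phi(s)e^{-ias}h(s)\,ds\bigr)_{a\in\Z}$ has $\ell^2$-norm
at most $\|\phi\|_*\sup\|h\|$. Fix a smooth $\phi$ supported in
$(-\pi,\pi)$ and equal to $1$ on $[0,1]$. Choose a Schwartz function
$\psi$ with $\|\phi-\psi\|_*\le\rho$ whose Fourier transform is
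supported in some interval $[-b,b]$. Put
\[
u_a(y)=\int\phi(s)e^{-ias}v(y^{ws})\,ds,\qquad
u_a'(y)=\int\psi(s)e^{-ias}v(y^{ws})\,ds.
\]
Fix $\beta\le1/4$ so that the number $n$ of integers with
$|a|\le\beta w$ satisfies $2C_0nb/w\le\eps/4$ for large $w$. The
Lipschitz hypothesis gives $\sum a^2\|u_a\|^2=O((1+\delta w)^2)$. So
for small $\delta$ and large $w$,
\begin{equation} \label{Etail}
\sum_{|a|>\beta w}\|u_a\|^2\le\rho^2,\qquad
\sum_a\|u_a-u'_a\|^2\le\rho^2.
\end{equation}

Let $X=(X_a)_{|a|\le\beta w}$, where $X_a$ is the matrix
$u_au_a^*/\|u_a\|$ (zero if $u_a=0$), and use the Hilbert--Schmidt
norm. The map $u\mapsto uu^*/\|u\|$ is $\sqrt2$-Lipschitz and ignores
scalar factors of modulus $1$. Up to such a factor, replacing $y$ by
$y^\tau$ in $u_a$ amounts to translating $\phi$ by $\tau/w$. Thus
$X/\rho$ is $C'/w$-Lipschitz along orbits and has complexity
$(C',C'\delta,w)$, where $C'$ depends only on $C$ and $\eta$. By Lemma
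\ref{Lslow} we may first pass to a subflow on whose orbits $X$ varies
by at most $\rho$. Secondly we freeze $M=\kappa_L*X$, taking $L$ so
large that this is cheap enough. Now the matrices $M_a$ are positive
semidefinite and constant on orbits, and the numbers
$e_a=\|M_a-X_a\|$ satisfy $\sum e_a^2\le\rho^2$.

Let $\lambda_1\ge\lambda_2$ be the two largest eigenvalues of $M_a$,
let $\rho'=\rho/\sqrt n$, and put
$G_a=(M_a-\lambda_2)_+/(\lambda_1+\rho')$. This is a contraction of
rank at most one, continuous in $y$ and constant on orbits. If
$r=\|u_a\|$, then $\lambda_2\le e_a$, $|\lambda_1-r|\le e_a$ and
$X_au_a=ru_a$. Hence $\|(\lambda_1+\rho')G_au_a-ru_a\|\le2e_ar$, and
so $\|G_au_a-u_a\|\le3e_a+\rho'$. Define
\[
f=(f_a)_{|a|\le\beta w},\qquad f_a=G_au'_a.
\]
By \eqref{Etail}, $f$ is within $6\rho$ of $(u_a)_{a\in\Z}$ in
$\ell^2$. If $f(y_1)=f(y_2)$, Parseval's formula therefore bounds the
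integral in (ii) by $(12\rho)^2w/(2\pi)\le\eta w$.

Along an orbit $f_a$ has spectrum in $[(a-b)/w,(a+b)/w]$, so
$\|f_a\|^2$ has bandwidth $2b/w$. Thirdly we freeze these $n$
functions. Along each remaining orbit, $f_a$ is a fixed vector times
an entire function $h$ of exponential type with constant modulus on
$\R$. Then $h(z)\overline{h(\bar z)}$ is constant, so $h$ is zero or
has no zeros, and Hadamard's theorem gives $h(\tau)=ce^{i\theta\tau}$.
Consequently the \emph{signal} $\tau\mapsto f(y^\tau)$ has the form
$(e^{i\theta_a\tau}z_a)_a$, where the parameters $(\theta_a,z_a)_a$
lie in a fixed compact subset of $\R^D$ and $D=n(2N+1)=O(w^4)$.

Let $Y_1$ be the subflow of the remaining points whose signals have a
period in $(0,w^5]$, and let $E$ be a closed set of remaining points
disjoint from $Y_1$. Choose $A$ so that $[-A,A]$ carries more than two
thirds of $\int|\kappa'|$, and put $T=w^5/(2A)$. For a real polynomial
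$G$ in finitely many values of a signal $\sigma$, put
\[
\Psi_G(\sigma)=\int\kappa'(\tau/T)\,G(\sigma(\cdot+\tau))\,d\tau.
\]
This is linear in $G$ and is a smooth function of the $D$ parameters.
If $\sigma$ comes from $E$, then its translates by $|\tau|\le AT$ are
distinct. By the Tietze and Stone--Weierstrass theorems on the compact
set of signals, $G$ can be chosen bounded by $1$ and close in $L^1$ to
the sign of $\kappa'(\tau/T)$ on these translates. Then
$\Psi_G(\sigma)\ne0$. By compactness, finitely many functions $\Psi_G$
have no common zero among the parameters of signals from $E$. By
Sard's theorem, the same holds for $D+1$ generic linear combinations
of them, say $\Psi_{G_0},\dots,\Psi_{G_D}$. Regard each $G_j$ as a
function of $y$. The derivative of $\kappa_T*G_j$ along the flow is a
nonzero multiple of $\Psi_{G_j}$, so freezing these $D+1$ functions
removes all of $E$. Thus the fourth passage, to $Y_1$, costs at most
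$C_0(D+1)/T=O(1/w)$.
\end{proof}

\section{Paths in amenable groups} \label{Spaths}

Let $\Delta$ be the set of finitely supported probability measures on
$\Gamma$, with the $\ell^1$-metric. For a finite symmetric set
$S_0\ni1$, let $Y=Y(S_0)$ be the space of $1$-Lipschitz paths
$y\colon\R\to\Delta$ such that $x^{-1}x'\in S_0$ whenever
$x,x'\in\supp y(\tau)$. Give it the metric
$\sup_\tau\min(\|y_1(\tau)-y_2(\tau)\|_1,1/|\tau|)$ and the flow
$y^\tau(\sigma)=y(\sigma+\tau)$. By the Arzel\`a--Ascoli theorem, $Y$
is as in Notation \ref{Nflow}.

\begin{Thm} \label{Tpaths}
Suppose that $\Gamma$ satisfies Condition \ref{Cxi}, and let $\eps>0$.
Then there are a finite set $\cH$ of abelian subgroups and a finite
set $D\subseteq\Gamma$ such that $\cost(Y,Y_*)\le\eps$, where
\[
Y_*=\bigcup_{x\in\Gamma,\ H\in\cH}
\{y\mid\supp y(\tau)\subseteq xHD\text{ for all }\tau\}.
\]
\end{Thm}

Note that $Y_*$ is a locally finite union of closed flow-invariant
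sets, so it is a subflow.

\begin{proof}
Put $S=S_0^2$. If $|\tau-\tau'|\le1$, the supports of $y(\tau)$ and
$y(\tau')$ meet, so $x^{-1}x'\in S$ for $x$ in the first and $x'$ in
the second. For a given path $y$, let $\gamma(\tau)$ denote some
element of $\supp y(\tau)$.

Let $\eta=1/1000$ and $C=6\log|S|+1$. Choose $\delta\le1/8$ so that
$2\delta$ serves in Theorem \ref{Tperiodic} for $C,\eta,\eps/2$. Take
$\xi$ and a symmetric set $B\ni1$ from Condition \ref{Cxi}, and let
$w$ be a large integer. By the Johnson--Lindenstrauss lemma \cite{JL},
there is a linear map to a Euclidean space of dimension $O(w)$ which
multiplies all distances in $\xi(S^w)\cup\{0\}$ by factors in
$[1/2,1]$. Replace $\xi$ by its composite with this map, and put
\[
v(y)=\frac1{\sqrt w}\Bigl(\sum_{x,x'}y(0)_x\,y(j)_{x'}\,
\xi(x^{-1}x')\Bigr)_{j=1}^w.
\]
If $|\tau-\tau'|\le1$, every value of $\xi$ occurring in the $j$th sum
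for $v(y^\tau)$ is within $\delta$ of
$\xi(\gamma(\tau')^{-1}\gamma(\tau'+j))$. Hence $v$ is
$2\delta$-Lipschitz along orbits. Also the increments
$\gamma(i)^{-1}\gamma(i+1)\in S$, for the integers $i$ between $-Aw-1$
and $Aw+w$, determine $v(y^\tau)$ to within $\delta$ for
$|\tau|\le Aw$. So $v$ has complexity $(C,2\delta,w)$. Let $Y_1$ and
$f$ be given by Theorem \ref{Tperiodic}.

We next introduce functions which record approximate symmetries of a
path. Put $B'=S^2B^2S^2$, $\theta=1/(20|B|^2)$ and
$M=2/(\theta\min_{[0,1]}\kappa)$; these do not depend on $w$. For an
integer $p\ge0$ and $h\in\Gamma$, put
\[
a_{p,h}(y)=\sum_{x'^{-1}hx\in B'}y(0)_x\,y(p)_{x'},\qquad
F_{p,h}=M\kappa_w*a_{p,h}.
\]
This family is equivariant when $\Gamma$ acts on $h$ by conjugation.
It has values in $[0,M]$ and bandwidth $1/w$, and
$\sum_hF_{p,h}=M|B'|$.

\begin{Lem} \label{Labelian}
There is a choice of $\cH$ and $D$ with the following property. Let
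$y\in Y_1$, let $P\in[1,w^5]$ be a period of $f$ along its orbit, and
let $p$ be an integer with $|P-p|\le1$. If none of the functions
$F_{0,h}-1$ and $F_{p,h}-1$ takes both signs on the orbit, then
$y\in Y_*$.
\end{Lem}
\begin{proof}
Translating $y$, assume that $\gamma(0)=1$. Let
$I=\{0,\dots,w-1\}$, and for $t\in\Z$, $i\in I$ and $g\in\Gamma$ put
\[
E_i^t=\gamma(i+tP)B\gamma(i)^{-1},\qquad
I_g^t=\{i\in I\mid g\in E^t_i\}.
\]
Thus $\sum_g|I_g^t|=|B|w$. If $i<i'$ and
$E_i^t\cap E_{i'}^t=\emptyset$, then
\[
\gamma(i+tP)^{-1}\gamma(i'+tP)\notin B\gamma(i)^{-1}\gamma(i')B.
\]
In this case component $i'-i$ of $v(y^{\tau+tP})-v(y^\tau)$ has norm
at least $1/(4\sqrt w)$ for $i\le\tau\le i+1$. Since $f(y^{tP})=f(y)$,
Theorem \ref{Tperiodic}(ii) allows at most $16\eta w^2$ such pairs. So
we can choose $g_t(i,i')=g_t(i',i)\in E_i^t\cap E_{i'}^t$ for all but
$32\eta w^2$ ordered pairs.

Let $\Xi$ be the set of all $g'g^{-1}$ such that
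$|I_g^t\cap I_{g'}^{t'}|\ge\theta w$ for some $t$ and some
$t'\in\{t,t+1\}$, and let $L$ be the subgroup generated by $\Xi$. We
shall find finite sets $D_1,D_2$, independent of $y$, such that
\begin{equation} \label{Etwo}
\gamma(\tau)^{-1}\Xi\gamma(\tau)\subseteq D_1
\quad\text{and}\quad\gamma(\tau)\in LD_2\qquad\text{for all }\tau.
\end{equation}

Let $h=g'g^{-1}\in\Xi$, and put $p'=(t'-t)p$. For
$i\in I_g^t\cap I_{g'}^{t'}$ we have
$\gamma(i+t'P)^{-1}h\gamma(i+tP)\in B^2$, so
$a_{p',h}(y^{\tau+tP})=1$ for $i\le\tau\le i+1$. Hence
$F_{p',h}(y^{tP})\ge2$, and by hypothesis $F_{p',h}\ge1$ on the whole
orbit. Choose an integer $A$ so that $\kappa$ has mass less than $1/M$
outside $[-A,A]$. Then every point of the orbit is within time $Aw$ of
a point where $a_{p',h}>0$. This gives the first half of \eqref{Etwo},
with $D_1=S^RB'S^R$ and $R=Aw+w^5+1$.

Now fix $t$ and $t'\in\{t,t+1\}$. The number of triples for which
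$g_t(i,i')$ and $g_{t'}(i,i'')$ are defined but lie in different
cosets $Lg$ is at most
\[
\sum_{g'g^{-1}\notin L}|I_g^t\cap I_{g'}^{t'}|\,|I_g^t|\,|I_{g'}^{t'}|
\le\theta|B|^2w^3.
\]
Thus for independent uniform $i_1,\dots,i_4\in I$, the elements
$g_t(i_1,i_2)$, $g_t(i_2,i_3)$ and $g_{t'}(i_3,i_4)$ are defined and
lie in one coset with probability at least
$1-96\eta-2\theta|B|^2>3/4$. Let $\pi_t(c)$ be the probability that
$g_t(i_1,i_2)$ is defined and lies in the coset $c$. We have shown
that $\sum_c\pi_t(c)\pi_{t'}(c)>3/4$. Taking $t'=t$ gives a coset
$c_t$ with $\pi_t(c_t)>3/4$, and taking $t'=t+1$ gives $c_{t+1}=c_t$.
Therefore, for every $t$, some $E_i^t$ meets $c_0$, while
$c_0\subseteq LS^wBS^w$. This gives the second half of \eqref{Etwo},
with $D_2=S^wBS^{2w}BS^{w+w^5}$.

Write $\gamma(\tau)=ld$ with $l\in L$ and $d\in D_2$. Then
$h\mapsto l^{-1}hl$ maps $\Xi$ into the finite set $D_2D_1D_2^{-1}$.
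Two elements of $L$ which induce the same map on $\Xi$ differ by an
element of the center $H$ of $L$. Since $\Xi\subseteq D_1$ is finite,
the whole path lies in $HD$ for a finite set $D$ depending only on
$\Xi$. There are only finitely many possibilities for $\Xi$, and the
lemma follows.
\end{proof}

It remains to cut the orbits to which Lemma \ref{Labelian} does not
apply. Put $T_j=(2/3)^jw^5$, and let $Z_j$ be the union of $Y_*$ and
the orbits in $Y_1$ along which $f$ has a period in $(0,T_j]$. This is
a subflow, and $\cost(Y,Z_0)\le\eps/2$. Suppose that $T_j>2$. On the
relatively open set $O_0=Z_j\setminus Z_{j+1}$, the least period
$P(y)$ is the only period in $(0,T_j]$, and so it is continuous. For
$p\ge1$ put $O_p=\{y\in O_0\mid|P(y)-p|<1\}$. Apply Lemma \ref{Lmark}
on $Z_j$, with the set $O_p$ attached to $F_{p,h}$. Each point lies in
at most three of the sets $O_p$, so Lemma \ref{Labelian} gives
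\[
\cost(Z_j,Z_{j+1})\le3c_MM|B'|/w.
\]
Once $T_j\le2$, every orbit of $Z_j\setminus Y_*$ has a period in
$[1,2]$, and using $p=0,1$ we get the same bound for
$\cost(Z_j,Y_*)$. There are $O(\log w)$ steps, so by Lemma
\ref{Lcost} their total cost is at most $\eps/2$ when $w$ is large.
\end{proof}

\section{Controlled complexes} \label{Scontrol}

In this section and the next we fix $\cA$ with $K_*(\cA\rtimes H)=0$
for all $H\in\cV$. We put $\cB=\cA\rtimes\Gamma$ and
$\cB_g(P,Q)=\cA(gP,Q)$.

\begin{Not} \label{Ncontrol}
A statement holds for \emph{almost all} $i=(i_1,\dots,i_r)\in\N^r$ if,
for all but finitely many $i_1$, it holds for almost all
$(i_2,\dots,i_r)$; when $r=0$ this just means that it holds. Positive
numbers $\eps_i$ form a \emph{null family} if, for each $c>0$, we have
$\eps_i<c$ for almost all $i$.

A \emph{control space} $X$ of depth $r$ is a family
$(X_i)_{i\in\N^r}$ of $\Gamma$-sets with a nonempty collection of
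\emph{entourages}. An entourage is a family $U=(U_i)$ of
$\Gamma$-invariant reflexive symmetric relations on the $X_i$, and the
composite of two entourages must be contained in a third.

A \emph{complex} over $X$ has, for each $i$, a set of cells $e$, each
with a degree in $\Z$, an object of $\cB$, and a nonempty support
$|e|\subseteq X_i$. A \emph{map} of a given degree is a family of
column-finite matrices over $\cB$ of that degree such that, for some
entourage $U$ and almost all $i$,
\begin{equation} \label{Econtrol}
|e'|\subseteq U_i[g|e|]\quad
\text{if the entry from $e$ to $e'$ has nonzero $g$-component.}
\end{equation}
Maps which agree for almost all $i$ are identified. The differential
has degree $-1$ and square zero, and is required to satisfy the
stronger condition $|e'|\subseteq g|e|$ for all $i$. A complex is
\emph{finite} if it has finitely many cells for each $i$ and all the
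sets $|e|\times|e|$ lie in one entourage.

The finite complexes form a dg category $\cD(X)$. Replacing every
support $|e|$ by $U_i[|e|]$ gives an isomorphic complex. Doing this to
the source of a chain map allows us to form its cone, so $\cD(X)$ is
pretriangulated. We call $X$ \emph{acyclic} if $K_*(\cD(X))=0$.
\end{Not}

We use three constructions. \emph{Products} of control spaces of the
same depth have the product entourages. A sequence $X^1,X^2,\dots$ of
depth $r$ defines a \emph{sequence space} $X_{(n,i)}=X^n_i$ of depth
$r+1$, whose entourages are arbitrary sequences of entourages. In
depth $r\ge1$, the \emph{join} $X^0*X^1$ consists of triples
$(s,x_0,x_1)$ with $s\in[0,1]$, where $x_1$ is omitted if $s=0$ and
$x_0$ is omitted if $s=1$. Entourages $U^0,U^1$ and a null family
$\eps$ determine an entourage of the join, in which two triples are
related if
\begin{itemize}
\item $|s-s'|\le\eps_i$;
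\item $(x_0,x_0')\in U^0_i$, unless $s,s'\ge1-\eps_i$;
\item $(x_1,x_1')\in U^1_i$, unless $s,s'\le\eps_i$.
\end{itemize}
Let $\cX_0$ be the class of $\cV$-sets, with the diagonal as the only
entourage. Let $\cX_{r+1}$ be the closure, under binary products and
joins, of the class of sequence spaces with terms in $\cX_r$.

\begin{Prop} \label{Pacyclic}
Every member of $\cX_r$ is acyclic.
\end{Prop}
\begin{proof}
For a $\cV$-set $\coprod\Gamma/H_j$, the category $\cD$ is equivalent
to that of bounded complexes over $\bigoplus\cA\rtimes H_j$, so its
$K$-theory vanishes. For a sequence space we have
\begin{equation} \label{Eseq}
\cD(X)\simeq\colim_N\prod_{n\ge N}\cD(X^n).
\end{equation}
Kasprowski and Winges \cite{KW} proved that nonconnective $K$-theory
commutes with arbitrary products of small stable $\infty$-categories,
and hence of pretriangulated dg categories. So a sequence space with
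acyclic terms is acyclic. A product of sequence spaces is a sequence
space of products. By induction on the number of joins, it therefore
suffices to prove that $Z\times(X^0*X^1)$ is acyclic whenever
$Z\times X^0$, $Z\times X^1$ and $Z\times X^0\times X^1$ are. Here $Z$
may be a point.

Let $\cD=\cD(Z\times(X^0*X^1))$. Let $\cD_-$ and $\cD_+$ consist of
the complexes supported in $s\le1/2+\eps_i$ and $s\ge1/2-\eps_i$
respectively, for some null family, and let $\cD_0=\cD_-\cap\cD_+$. In
any finite complex, the cells supported in $s\le1/2$ span a subcomplex
in $\cD_-$ with quotient in $\cD_+$. By \eqref{Econtrol}, a chain map
from an object of $\cD_-$ to an object of $\cD_+$ factors through a
subcomplex of the target which lies in $\cD_0$. These two facts imply
that $\cD_+/\cD_0\to\cD/\cD_-$ is an equivalence of Verdier quotients.
Moving supports to $s=1/2$ shows that
$\cD_0\simeq\cD(Z\times X^0\times X^1)$. By symmetry it remains to
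prove that $K_*(\cD_-)=0$.

Up to equivalence, the objects of $\cD_-$ are supported in $s\le1/2$.
At the index $i$ put $N=i_1$, and let $h_j$ move all supports by
$s\mapsto\max(s-j/N,0)$. The maps $h_j$ preserve entourages uniformly
in $j$, so $T=\bigoplus_{j=0}^{N-1}h_j$ is an endofunctor. Since $1/N$
is null, identity matrices give a natural isomorphism
$T\cong\bigoplus_{j=1}^Nh_j$. Hence $\id\oplus T\cong T\oplus h_N$, so
$h_N$ induces the identity on $K_*(\cD_-)$. But $h_N$ factors through
$\cD(Z\times X^0)$.
\end{proof}

Let $Y=Y(S_0)$. A family $(Y_i)_{i\in\N^r}$ of subsets of $Y$ is
\emph{controllable} if there are $X\in\cX_r$, an entourage $U$ and
equivariant maps $f_i\colon Y_i\to X_i$ such that
$(f_i(y),f_i(y'))\in U_i$ in each of two cases: when $y$ and $y'$ are
joined by an orbit segment in $Y_i$ of length at most $1$, and when
$y'$ lies in a sufficiently small neighborhood of $y$ in $Y_i$. This
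property passes to subsets. A family of continuous functions on the
$Y_i$ is \emph{slow} if their oscillations on such segments are
bounded by a null family.

\begin{Lem} \label{Lglue}
A sequence of controllable families of depth $r$ is a controllable
family of depth $r+1$. Moreover, for $r\ge1$, each of the following
implies that $(Y_i)$ is controllable.
\begin{enumerate}[\normalfont(i)]
\item There are slow functions $s_i\colon Y_i\to[0,1]$ such that the
families $\{s_i<1\}$ and $\{s_i>0\}$ are controllable.
\item There are $d\in\N$, $\cV$-sets $\Lambda_i$, and equivariant maps
$Y_i\to[0,1]^{\Lambda_i}$, continuous and slow in the supremum norm,
whose values have at most $d$ nonzero coordinates and maximum at least
$1/d$.
\item All the $Y_i$ lie in one closed set which contains no whole
orbit.
\end{enumerate}
\end{Lem}
\begin{proof}
The first statement is immediate. For (i), map to the join, using
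$s_i$ as the first coordinate. If $s_i$ oscillates by at most $\eps_i$
on a segment, then either the segment lies in $\{s_i<1\}$ or
$s_i\ge1-\eps_i$ throughout, and similarly at $0$. This is what the
entourages of the join require.

For (ii), let $t_a$ be the difference between the $a$th and $(a+1)$st
largest coordinates (padded with zeros), for $1\le a\le d$. These
functions are slow, and at each point some $t_a\ge1/d^2$. On
$\{t_a>0\}$, the positions of the $a$ largest coordinates define a
locally constant equivariant map to the $\cV$-set of $a$-element
subsets of $\Lambda_i$. So the family $\{t_a>0\}$ is controllable. Now
apply (i) successively to the functions $\min(1,d^2t_a)$.

For (iii), choose a continuous function $\rho\ge0$ on $Y$ whose zero
set is the given closed set. By compactness of $Y/\Gamma$, the
quantity $R(y,\tau)=|\int_0^\tau\rho(y^\sigma)\,d\sigma|$ tends to
infinity with $|\tau|$, uniformly in $y$. The functions
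$y\mapsto\sup_\tau(y(\tau)_x-R(y,\tau))$, indexed by $x\in\Gamma$, are
constant on orbit segments in the zero set and satisfy (ii).
\end{proof}

\begin{Prop} \label{Pcontrol}
If $\Gamma$ satisfies Condition \ref{Cxi}, then the constant family
$(Y)_{i\in\N^3}$ is controllable.
\end{Prop}
\begin{proof}
Write $i=(n,l,m)$. For each $n$, take $\cH$, $D$ and $Y_*$ from
Theorem \ref{Tpaths} with $\eps=1/(4n)$. For
$\alpha=xH\in\coprod_{H\in\cH}\Gamma/H$ put
\[
F_\alpha(y)=\inf_\tau\bigl(y(\tau)(xHD)+|\tau|/l\bigr),\qquad
O_{n,l}=\{y\mid\max_\alpha F_\alpha(y)>1/2\}.
\]
The set $O_{n,l}$ is open and contains $Y_*$. The functions $F_\alpha$
are $1/l$-Lipschitz along orbits, and at most $|S_0||D||\cH|$ of them
are nonzero at any point. So for fixed $n$ the family
$(O_{n,l})_{(l,m)}$ is controllable, by Lemma \ref{Lglue}(ii).

Now fix $n$ and $l$. There is a closed set $W$ with $\capa W<1/(2n)$
which meets the orbit of every point outside $O_{n,l}$. Choose a
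closed neighborhood $W'$ of $W$ with $\capa W'<1/(2n)$, and a
continuous $\chi\colon Y\to[0,1]$ which vanishes outside $W'$ and
equals $1$ on an open set $V\supseteq W$. Choose also a continuous
$\chi'\colon Y\to[0,1]$ which equals $1$ outside $O_{n,l}$ and has
closed support in the open set $V^\R$. Put
\[
s(y)=\sup_\tau\bigl(\chi(y^\tau)-|\tau|/n\bigr),\qquad
s'(y)=\sup_\tau\bigl(\chi'(y^\tau)-|\tau|/l\bigr).
\]
The set $\{s>0\}$ lies in the closed set $(W')^{[-n,n]}$, which has
mass less than $1$ for every invariant probability measure and so
contains no whole orbit. The set $\{s<1,\ s'>0\}$ lies in the closed
set $(\supp\chi')^{[-l,l]}\setminus V$, which contains no whole orbit
either. By Lemma \ref{Lglue}(iii), both sets are controllable as
constant families indexed by $m$.

Next let $l$ vary. The functions $s'$ are slow and
$\{s'<1\}\subseteq O_{n,l}$, so by Lemma \ref{Lglue}(i) the family
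$\{s<1\}$, indexed by $(l,m)$, is controllable. Finally let $n$ vary.
The functions $s$ are slow, and Lemma \ref{Lglue}(i) applies once
more.
\end{proof}

\section{$K$-theory of amenable groups} \label{Stransfer}

By Lemmas \ref{Lamen} and \ref{Lreduce} and Proposition
\ref{Pcontrol}, Theorem \ref{Tmain} is a consequence of the following
result, which is valid for any group.

\begin{Thm} \label{Ttransfer}
Suppose that for each $S_0$ the constant family $Y(S_0)$ is
controllable in some depth $r\ge1$. Then $K_*(\cB)=0$.
\end{Thm}
\begin{proof}
Step 1. \emph{A monoid of paths.}
Let $M$ be the set of piecewise linear $1$-Lipschitz paths
$m\colon[0,|m|]\to\Delta$ which run from the vertex $1$ to a vertex
$g(m)$, and which either are constant or have $|m|\ge1$. It is a
monoid, $mm'$ being $m$ followed by $g(m)m'$. For a pair
$\lambda=(b,\Sigma)$, with $b\ge2$ an integer and $\Sigma\ni1$ a
finite subset of $\Gamma$, let $M_\lambda$ consist of the paths
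supported in $\Sigma$ which have $|m|\le b$ and at most $b$ linear
pieces. Extend paths by constants, and topologize $M_\lambda$ by
$|m|$ and uniform convergence. It is compact.

The union $\cM$ of the singular simplicial sets of the $M_\lambda$ is
a simplicial monoid, and $\cM=\coprod_g\cM_g$ according to the
endpoint. Each $\cM_g$ is weakly contractible. Indeed the paths in
$M_\lambda$ which end at $g$ can first be prolonged by constants to
duration $b$, and then be deformed linearly to one such path, all
within a larger $M_{\lambda'}$.

Let $\cM^\lambda$ be the simplicial submonoid generated by the
singular simplices of $M_\lambda$. Define a dg category $\cB^\lambda$
with the objects of $\cB$ and the morphism complexes
\[
\cB^\lambda(P,Q)=\bigoplus_g\cB_g(P,Q)\otimes C_*(\cM^\lambda_g),
\]
using normalized chains and the shuffle product. Augmentation gives a
quasi-equivalence $\colim_\lambda\cB^\lambda\to\cB$. So it suffices to
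prove, for each $\lambda$, that $K_*(\cB^\lambda)\to K_*(\cB)$ is
zero. Fix $\lambda$, put $Y=Y(\Sigma^{-1}\Sigma)$, and take $X$, $U$
and $f_i$ from the definition of controllability. By the Lebesgue
number lemma there are numbers $L_i\ge i_1$ such that paths which are
within $1/L_i$ of each other on $[-L_i,L_i]$ have $U_i^2$-related
images under $f_i$.

\medskip\noindent
Step 2. \emph{The fiber of the transfer.}
Let $Z_i$ be the set of restrictions to $[0,4L_i]$ of products of
elements of $M_\lambda$, extended by constants if necessary, with the
uniform topology. Elements of $M_\lambda$ act on $Z_i$ by left
multiplication followed by restriction, so $\cM^\lambda$ acts on its
singular simplicial set. Multiplication by constant paths of
increasing duration contracts $Z_i$ to a point.

We claim that $Z_i$ is a finite polyhedron. Nonconstant factors have
duration at least $1$, so boundedly many factors suffice. Thus $Z_i$
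is the continuous image of a compact semialgebraic set of break times
and slopes. Each coordinate of the difference of two elements of $Z_i$
has at most $q$ changes of sign, for some $q$. If it is not zero, it
is therefore not orthogonal to all polynomials of degree at most $q$.
Hence the moments of order at most $q$ of the finitely many relevant
coordinates embed $Z_i$ in a Euclidean space. They are semialgebraic
functions of the parameters, so the image is a compact semialgebraic
set, and such a set is triangulable.

Define $p\colon Z_i\to Y$ by $p(z)(\tau)=z(2L_i+\tau)$, extended by
constants. If $|m|\le L_i$, then
\begin{equation} \label{Eshift}
p(mz)\text{ and }g(m)\,p(z)^{-|m|}\text{ agree on }[-L_i,L_i].
\end{equation}

\medskip\noindent
Step 3. \emph{The transfer.}
For an object $P$, let $T(P)$ be the complex $P\otimes C_*(Z_i)$ over
$X$. Its cells are the nondegenerate singular simplices $\sigma$, with
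supports $f_ip(\operatorname{im}\sigma)$. For $a\in\cB_g(P,Q)$ and a
simplex $\mu$ of $\cM^\lambda_g$, let $a\otimes\mu$ act by $a$ and the
shuffle product with $\mu$. The paths in $\mu$ have duration at most
some integer $c$. So by \eqref{Eshift} condition \eqref{Econtrol}
holds with $U^{c+2}$ whenever $L_i\ge c$, which is the case for almost
all $i$. Thus $T$ is a dg functor from $\cB^\lambda$ to complexes over
$X$.

Each $T(P)$ is homotopy equivalent over $X$ to a finite complex. To
see this, triangulate $Z_i$ with simplices of diameter less than
$1/L_i$, order the vertices, and let $\iota$ be the inclusion of the
simplicial chains in the singular chains. The simplicial chains give a
finite complex. For a singular simplex $\sigma$, let $Z(\sigma)$ be
the smallest subcomplex containing its image. Since $\iota$ is a
homology isomorphism on every subcomplex, induction on the dimension
of $\sigma$ produces a chain retraction $\pi$ of $\iota$ and a
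homotopy $h$ from the identity to $\iota\pi$ such that $\pi\sigma$ and
$h\sigma$ are chains in $Z(\sigma)$. Every point of $Z(\sigma)$ is
within $1/L_i$ of the image of $\sigma$, so $\pi$ and $h$ satisfy
\eqref{Econtrol} with $U^2$.

Consequently $T$ induces a map $K_*(\cB^\lambda)\to K_*(\cD(X))$. Let
$*$ be the one-point control space of depth $r$, and forget the
supports. Since $Z_i$ is contractible, the augmentations
$C_*(Z_i)\to\Z$ give a natural homotopy equivalence from $T$ to the
composite $\cB^\lambda\to\cB\to\cD(*)$, in which the second functor
forms constant families. So
$K_*(\cB^\lambda)\to K_*(\cB)\to K_*(\cD(*))$ factors through
$K_*(\cD(X))$, which is zero by Proposition \ref{Pacyclic}. Finally
$K_*(\cB)\to K_*(\cD(*))$ is injective: apply \eqref{Eseq} $r$ times,
noting that each diagonal map into a product is split by a projection.
\end{proof}

\section{Whitehead groups, the strong Bass conjecture and idempotents}
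\label{Sapp}

\begin{proof}[Proof of Theorem \ref{Twh}]
For a torsion-free group and a regular ring $k$, Conjecture \ref{CFJ}
implies that $\Wh^k(\Gamma)$ and the negative $K$-groups of $k\Gamma$
vanish and that $K_0(k)\to K_0(k\Gamma)$ is bijective
\cite[Theorem 0.2]{BLRapp}. Now apply Theorem \ref{Tmain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TK0}]
By \cite{DQR}, the virtually cyclic groups in Conjecture \ref{CFJ} may
be replaced by the groups $G$ and $G\rtimes_\alpha\Z$ with $G$ finite.
For the latter, the twisted Bass--Heller--Swan theorem \cite{LS} shows
that the cofiber of assembly relative to the finite subgroups has
homotopy groups $NK_n(kG,\alpha)\oplus NK_n(kG,\alpha^{-1})$. These
vanish for $n\le0$: in such degrees we may factor out the nilpotent
radical of $kG$, and the quotient is regular. By Theorem \ref{Tmain},
the corresponding cofiber for $\Gamma$ is a homotopy colimit of such
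cofibers, so it too has no homotopy in degrees $n\le0$. Hence
$H_n^\Gamma(E_{\mathrm{fin}}\Gamma;\mathbf K_k)\to K_n(k\Gamma)$ is
onto for $n\le0$. It is also injective, because passing from finite to
virtually cyclic subgroups is injective on the source of assembly
\cite{Bartels}. The Artinian rings $kG$ have no negative $K$-theory,
so the left side is $0$ for $n<0$ and $\colim_GK_0(kG)$ for $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TBass}]
The argument of \cite[\S5]{FL} proves (i) for every group $\Gamma$
such that $K_0(F\Gamma)\otimes\mathbb Q$ is induced from finite
subgroups for all fields $F$ of prime characteristic; it is stated in
this form in \cite[Theorem 0.7]{BLRapp}. Theorem \ref{TK0} supplies
the hypothesis.

For (ii), replace $k$ by its field of fractions. The rings $kG$, for
$G$ a finite subgroup, are local, so Theorem \ref{TK0} shows that the
augmentation induces an isomorphism $K_0(k\Gamma)\to\Z$. Let $e$ be an
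idempotent. Replacing it by $1-e$ if necessary, we may assume that its
augmentation is $0$. Then
$ek\Gamma\oplus(k\Gamma)^n\cong(k\Gamma)^n$ for some $n$. Group
algebras of amenable groups are stably finite \cite{AOP}, and
therefore $e=0$.
\end{proof}

\end{document}
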